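\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\title{H\"older regularity of the surface energy density of random weak membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the planar weak membrane energy with independent, identically distributed breaking thresholds. Its homogenized surface energy density is the time constant of first-passage percolation on $\Z^2$. We prove that this norm is of class $C^{1,\alpha}$ away from the origin, for some $\alpha>0$, whenever the law has finite moments and gives mass less than $1/2$ to the bottom of its support. Hence the Wulff shape is uniformly convex of power type, whereas for periodic thresholds it is always a polygon. The proof is an induction on scales, in which pieces of a long geodesic are reused to lower the cost of transversal displacements.
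\end{abstract}

\section{Introduction}

The weak membrane of Blake and Zisserman \cite{BZ} is a lattice model for image segmentation and for brittle fracture. Neighbouring sites are joined by springs, which respond quadratically up to a threshold and break beyond it. For a domain $\Omega\subset\R^2$ and a function $u$ on $\varepsilon\Z^2\cap\Omega$ the energy is
\begin{equation}\label{Feps}
F_\varepsilon(u)=\sum_{\{i,j\}}\min\big\{(u(\varepsilon i)-u(\varepsilon j))^2,\ \varepsilon c_{ij}\big\},
\end{equation}
where the sum runs over the edges of $\Z^2$ with $\varepsilon i,\varepsilon j\in\Omega$. For constant thresholds $c_{ij}$, Chambolle \cite{Ch} identified the $\Gamma$-limit as an anisotropic Mumford--Shah functional. Kreutz \cite{K} treated thresholds that vary from edge to edge. When these homogenize, his theorem gives the limit
\begin{equation}\label{Flim}
F(u)=\int_\Omega|\nabla u|^2\,\mathrm{d}x+\int_{S(u)}\varphi(\nu_u)\,\mathrm{d}\mathcal H^1,
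\end{equation}
where $\varphi$ is the surface tension of the spin system with couplings $c_{ij}$. The thresholds therefore act only through $\varphi$, and the shape of $\varphi$ decides which edge directions the model favours.

\bigskip

For periodic thresholds this shape is understood. As observed in \cite{K} and proved by Chambolle and Kreutz \cite{CK}, $\varphi$ is crystalline, so no periodic design removes the corners. One can remove them by replacing $\Z^2$ with an isotropic random lattice \cite{Ruf}. The simplest alternative is to keep the pixel grid and to draw the thresholds independently. Then $\varphi$ is the time constant of first-passage percolation \cite{BP}, whose regularity is a classical problem of that theory \cite{ADH}.

Stationarity alone gives no regularity \cite{HM}. For independent weights, Auffinger and Damron \cite{AD} proved differentiability at the endpoints of the flat pieces found by Durrett and Liggett \cite{DL}. Bakhtin and Dow \cite{BD} proved differentiability for models in continuous space, where the environment can be sheared. The closest results are very recent. A preprint of OpenAI \cite{OAI} obtains differentiability on $\Z^2$ for Gamma distributed weights, and strict convexity for exponential weights. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} prove differentiability for directed last-passage percolation with general weights. These statements are qualitative. We know of no earlier modulus of continuity for $\nabla\varphi$, for any law on $\Z^2$.

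\bigskip

In this article we prove that
\begin{equation*}
|\nabla\varphi(\nu)-\nabla\varphi(\nu')|\le C|\nu-\nu'|^\alpha\qquad\text{for all }\nu,\nu'\in S^1,
\end{equation*}
with some $\alpha>0$. This holds for every atomless law of the thresholds on a compact subinterval of $(0,\infty)$, and for two-phase mixtures in which the weaker springs are the minority. For the time constant we also allow unbounded weights, so the exponential and Gamma laws are included.

\bigskip

The idea is as follows. Fix a direction and subtract from the passage time a linear functional that supports the time constant there. Let $U(T)$ be the remaining cost of moving transversally by $T$, once up and once down. At a corner $U(T)$ has order $T$. A long geodesic has vanishing mean cost, but it does move up and down. It therefore contains pieces which, on average, achieve a transversal displacement for free, and copies of these pieces occur with a probability that is bounded below. A path that climbs steadily passes through many independent regions. It can thus search for such a copy at almost no extra cost, and use it. In this way $U(T)/T$ drops by a fixed factor when $T$ grows by a fixed factor.

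To keep both factors fixed we must work in rectangles adapted to the slope of the geodesic, and we must join paths with errors of order $U(T)$, without logarithmic loss. A lower bound on fluctuations then shows that the drop occurs at a positive proportion of all scales.

Several tools are borrowed. Cutting a geodesic into disjoint pieces and applying the van den Berg--Kesten inequality goes back to Kesten \cite{Ke} and Alexander \cite{Al}. Lemma \ref{animal} is a bound of the type known for greedy lattice animals \cite{CGGK}, and Lemma \ref{chain} is Kolmogorov's chaining. Lemma \ref{fluct} follows ideas of \cite{WA,NP,LNP}. We do not use the results of \cite{OAI,JRS}.

\bigskip

Section 2 collects notation and known facts. Section 3 states the main theorem and its consequences for \eqref{Feps}. Section 4 contains the induction on scales, and Section 5 completes the proof.

\section{Notation and Preliminaries}

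Let $(\tau_e)$ be independent, identically distributed, non-negative random variables indexed by the edges of $\Z^2$. A path is a finite nearest-neighbour walk. We write $\tau(\pi)$ for the sum of the weights along a path $\pi$, and $\tau(a,b)$ for the infimum of $\tau(\pi)$ over paths from $a$ to $b$. A self-avoiding minimizer is called a geodesic.

For $z\in\R^2$ let $[z]$ be the lattice point with $z\in[z]+[-\frac12,\frac12)^2$, and let $z^\perp$ be the rotation of $z$ by a right angle. The points $[z]$ and $[z']$ can be joined by a path with at most $4(1+|z-z'|)$ edges that stays within distance $2$ of the segment from $z$ to $z'$. We call such a path straight. Positive and negative parts are denoted by $a_+$ and $a_-$.

\begin{theorem}[\cite{CD}; \cite{Ke}, Proposition 5.8 and Theorem 6.1]\label{known}
Assume $\E\tau_e^2<\infty$ and $\P(\tau_e=0)<\frac12$.
\begin{itemize}
\item[(i)] There is a norm $\mu$, the time constant, such that $\tau(0,[nv])/n\to\mu(v)$ almost surely and in $L^1$ for each $v\in\R^2$. Moreover $\E\tau(0,a)\ge\mu(a)$ for $a\in\Z^2$.
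\item[(ii)] There is $c>0$ such that, with probability at least $1-c^{-1}e^{-ck}$, every self-avoiding path from $0$ with at least $k$ edges has $\tau(\pi)\ge ck$.
\end{itemize}
\end{theorem}

In particular geodesics exist almost surely, and for large $n$ a geodesic from $0$ to $[nv]$ has at most $C|v|n$ edges, with $C$ deterministic.

We use two correlation inequalities. \emph{Harris' inequality} \cite{Ha} states that $\E[X\one_E]\le\E[X]\,\P(E)$ if $X$ is an integrable increasing function of the weights and $E$ is a decreasing event. For the second, suppose that each path $\pi$ in a finite collection is assigned a set $I_\pi\subset\R$ which contains, with any number, all smaller ones. Call $\pi$ \emph{marked} if $\tau(\pi)\in I_\pi$. The \emph{BK inequality} \cite{BK,AGH} states that, for any subcollections $\mathcal P_1,\dots,\mathcal P_k$,
\begin{equation*}
\P(\text{there are edge-disjoint marked }\pi_t\in\mathcal P_t,\ t\le k)\le\prod_{t=1}^k\P(\mathcal P_t\text{ contains a marked path}).
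\end{equation*}

Finally we record three estimates for random variables.

\begin{lemma}\label{sums}
Let $\kappa\ge2$ and let $X_1,\dots,X_n$ satisfy $\|X_t\|_{L^\kappa}\le U$. Then $\|\max_t|X_t|\|_{L^\kappa}\le n^{1/\kappa}U$. Suppose in addition that the variables whose indices lie in the same residue class modulo $r$ are independent, and let $X=\sum_tX_t$.
\begin{itemize}
\item[(i)] $\|X-\E X\|_{L^\kappa}\le C(\kappa,r)\sqrt n\,U$.
\item[(ii)] If all $X_t\ge0$ and $\P(E)\ge p$, then $\E X-\E[X\,|\,E]\le U\sqrt{2rn\log(1/p)}$.
\end{itemize}
\end{lemma}
\begin{proof}
The first claim follows by bounding the maximum of the $|X_t|^\kappa$ by their sum. Part (i) is the Marcinkiewicz--Zygmund inequality in each class. For (ii), non-negativity gives $\log\E e^{-s(X_t-\E X_t)}\le s^2U^2/2$ for $s>0$. H\"older's inequality over the classes yields $\log\E e^{-s(X-\E X)}\le rns^2U^2/2$. By Jensen's inequality, $s(\E X-\E[X\,|\,E])\le\log(1/p)+rns^2U^2/2$. Now optimize in $s$.
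\end{proof}

\section{The Main Theorem}

Let $\tau_*$ be the minimum of the support of $\tau_e$. We assume
\begin{itemize}
\item[(H1)] $\E\tau_e^k<\infty$ for every $k\in\mathbb N$;
\item[(H2)] $\P(\tau_e=\tau_*)<\frac12$.
\end{itemize}
A linear functional $\ell$ \emph{supports $\mu$ at $u$} if $\ell\le\mu$ and $\ell(u)=\mu(u)$.

\begin{theorem}\label{main}
Assume (H1)--(H2). There are $\alpha\in(0,1]$ and $C<\infty$, depending only on the law of the weights, such that for every $u\in S^1$ and every $\ell$ supporting $\mu$ at $u$,
\begin{equation}\label{mainest}
0\le\mu(v)-\ell(v)\le C|v-u|^{1+\alpha}\qquad\text{for all }v\in\R^2.
\end{equation}
Consequently $\mu$ is differentiable on $\R^2\setminus\{0\}$, and $|\nabla\mu(u)-\nabla\mu(u')|\le C|u-u'|^\alpha$ for all $u,u'\in S^1$.
\end{theorem}

The theorem is deduced in Section 5 from Propositions \ref{horizontal} and \ref{vertical} and Lemma \ref{fluct}. For weak membranes it reads as follows.

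\begin{corollary}\label{membrane}
Let $\Omega\subset\R^2$ be bounded, open and Lipschitz. Let the thresholds $c_{ij}$ be independent with a common law that has compact support in $(0,\infty)$ and satisfies (H2). Then almost surely $F_\varepsilon$ $\Gamma$-converges in $L^1(\Omega)$ to the functional \eqref{Flim} on $GSBV^2(\Omega)\cap L^1(\Omega)$, where $\varphi$ is a deterministic norm in $C^{1,\alpha}_{\rm loc}(\R^2\setminus\{0\})$. The Wulff shape $\mathcal W=\{\zeta:\zeta\cdot\nu\le\varphi(\nu)\text{ for all }\nu\}$ satisfies
\begin{equation}\label{wulff}
\mathrm{dist}\Big(\frac{\zeta+\zeta'}2,\partial\mathcal W\Big)\ge c\,|\zeta-\zeta'|^{1+1/\alpha}\qquad\text{for all }\zeta,\zeta'\in\mathcal W.
\end{equation}
\end{corollary}
\begin{proof}
By \cite[Theorem 3.1 and Remark 3.2]{K}, every subsequential $\Gamma$-limit has bulk density $|\nabla u|^2$ and the surface density of the associated spin system. By \cite{BP}, the spin energies converge almost surely, with density $\varphi(\nu)=\mu(\nu^\perp)$. Here $\mu$ is the time constant of the dual lattice, each dual edge carrying the threshold of the edge it crosses. So Theorem \ref{main} applies to $\varphi$.

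For $\zeta\ne\zeta'$ in $\mathcal W$ let $e=(\zeta-\zeta')/|\zeta-\zeta'|$. For $\nu\in S^1$ and $t>0$, \eqref{mainest} gives
\begin{equation*}
(\zeta+\zeta')\cdot\nu+t|\zeta-\zeta'|\le\varphi(\nu+te)+\varphi(\nu-te)\le2\varphi(\nu)+2Ct^{1+\alpha}.
\end{equation*}
The choice $4Ct^\alpha=|\zeta-\zeta'|$ yields \eqref{wulff}.
\end{proof}

\begin{remark}
Some randomness is necessary, since constant weights give a multiple of the $\ell^1$ norm. Beyond $\P(\tau_e=0)<\frac12$, hypothesis (H2) is used only in Lemma \ref{fluct}. We do not treat larger atoms at $\tau_*$, longer interactions or higher dimensions. Our exponent $\alpha$ is very small, while one expects \eqref{mainest} to hold with $\alpha=1$.
\end{remark}

\section{Asymptotic Analysis}

From now on we assume (H1)--(H2) and fix $u\in S^1$ and a functional $\ell$ supporting $\mu$ at $u$. The letters $c,C,C_0,C_1,C_2$ denote positive constants that depend only on the law of the weights, and not on $u$ or $\ell$.

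We use the linear coordinates
\begin{equation*}
x(z)=\ell(z),\qquad y(z)=z\cdot u^\perp,
\end{equation*}
and a pair $(x,y)$ always refers to these coordinates. We call $y$ the height. Since $\mu$ is a norm, the change of coordinates and its inverse are bounded by $C$. Fix $C_0\ge1$ with $|x(z)|\le C_0|z|$. The function $\psi=\mu-x$ is non-negative and sublinear, and $\psi(x,0)=0$ for $x\ge0$. Our aim is to bound $\psi(1,\theta)$ for small $\theta$. We set
\begin{equation*}
Q(L,T)=[-L,L]\times[-T,T],\qquad\Sigma(z,w)=\{z':|y(z')-y(z)|\le w+2\}.
\end{equation*}

The \emph{excess} of a path $\pi$ from $a$ to $b$ is $h(\pi)=\tau(\pi)-x(b-a)$. For $z,z'\in\R^2$ and $D\subset\R^2$ let
\begin{equation*}
h(z,z';D)=\inf\{\tau(\pi):\pi\text{ joins }[z]\text{ to }[z']\text{ inside }D\}-x(z'-z).
\end{equation*}
We omit $D$ if $D=\R^2$. This is an increasing function of the weights in $D$, and it satisfies the triangle inequality. Theorem \ref{known}(i) and subadditivity give
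\begin{equation}\label{basic}
\E h(z,z')\ge-2C_0,\qquad0\le\psi(v)\le\sup_z\E h(z,z+v).
\end{equation}

\bigskip

We first study the pieces of long paths. Given $L\ge C_0$ and $T\ge1$, we cut a self-avoiding path from $0$ as follows. Each piece ends at the first vertex where $x$ differs by at least $L$, or $y$ by at least $T$, from its value at the start of the piece. The incomplete final part is discarded. We write $N$ for the number of pieces, $\Delta_k=(x_k,y_k)$ for the displacement of the $k$-th piece, and $h_k$ for its excess. The piece is \emph{vertical} if $|y_k|\ge T$. Otherwise it is \emph{forward} if $x_k\ge L$ and \emph{backward} if $x_k\le-L$. Every piece lies in $Q(2L,2T)$ translated to its starting point, and backward pieces have positive excess.

\begin{lemma}\label{animal}
Let sets $I_\pi$ as in the BK inequality be given for all self-avoiding paths that lie in $Q(4L,4T)$ translated to their starting point. Suppose that, for every translate of $[0,L]\times[0,T]$, the probability that a marked path starts in it is at most $q\le10^{-4}$. Then almost surely, for all large $N$ and every self-avoiding path from $0$ with $N$ pieces, the pieces contain in total at most $200\sqrt q\,N$ edge-disjoint marked subpaths.
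\end{lemma}
\begin{proof}
Let $R=\lfloor(2592q)^{-1/2}\rfloor\ge1$. Group the pieces into $N'=\lceil N/R\rceil$ runs of at most $R$ consecutive pieces, and tile the plane by rectangles of size $2RL\times2RT$. A run lies in the $3\times3$ block of tiles around the tile where it starts. So there are at most $9^{N'}$ sequences of starting tiles. A marked path starts in a given block with probability at most $36R^2q$.

There are at most $4^{N'}$ ways to distribute $N'$ marked subpaths among the runs. By the BK inequality, the probability that some path with $N'$ runs contains $N'$ edge-disjoint marked subpaths is at most $(1296R^2q)^{N'}\le2^{-N'}$. The Borel--Cantelli lemma completes the proof.
\end{proof}

The size of negative excesses is measured by
\begin{equation*}
Y=Y(L,T)=C_0+\sup_z\E\max\{h(\pi)_-:\pi\text{ is a path in }z+Q(5L,5T)\}.
\end{equation*}
Let also $0<L_*\le L$ and $0<T_*\le T$. For $z,\Delta\in\R^2$ and $h\in\R$, let $E(z,\Delta,h)$ be the event that some path in $z+Q(3L,3T)$ joins $z+Q(L_*,T_*)$ to $z+\Delta+Q(L_*,T_*)$ and has excess at most $h$. This event is decreasing. We say that $(\Delta,h)$ is \emph{$p$-available} if $\P(E(z,\Delta,h))\ge p$ for some $z$. In that case, by invariance under lattice translations, every point $z'$ is within distance $1$ of such a $z$. We call the corresponding event a \emph{copy of $(\Delta,h)$ at $z'$}.

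\begin{lemma}\label{pieces}
For each $\eta\in(0,1)$ there are $\lambda,q>0$, depending only on $\eta$, with the following property. Let $L,T,L_*,T_*$ be as above and
\begin{equation*}
p=q\Big(\frac{L_*T_*}{LT}\Big)^2.
\end{equation*}
Almost surely, for all large $N$ and every self-avoiding path from $0$ with $N$ pieces, there is a set $\G\subset\{1,\dots,N\}$ of good pieces such that
\begin{itemize}
\item[(i)] $N-\#\G\le\eta N$ and $\sum_{k\notin\G}(h_k)_-\le\eta YN$;
\item[(ii)] for $k\in\G$ we have $h_k\ge-\lambda Y$, and $(\Delta_k,h_k)$ is $p$-available.
\end{itemize}
\end{lemma}
\begin{proof}
A single edge has excess at least $-C_0\ge-Y$. Hence, for $t\in\mathbb N$, a self-avoiding path of excess at most $-4tY$ contains $t$ edge-disjoint subpaths of excess at most $-3Y$. By the Markov and BK inequalities, a given translate of $Q(5L,5T)$ contains such a path with probability at most $3^{-t}$.

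Set $\lambda=4t+1$. A piece with $h_k<-\lambda Y$ contains at least $(h_k)_-/(2\lambda Y)$ edge-disjoint subpaths of excess at most $-4tY$. By Lemma \ref{animal}, the number of such pieces is at most $200\cdot3^{-t/2}N$, and the sum of their $(h_k)_-$ is at most $400\lambda3^{-t/2}YN$. Choose $t$ so large that these bounds are below $\eta N/2$ and $\eta YN/2$.

Next consider the paths that lie in $Q(2L,2T)$ translated to their starting point. Mark such a path if the pair formed by its displacement and its excess is not $p$-available. Availability is preserved when $h$ increases, so this marking has the form required in Lemma \ref{animal}.

Tile the plane by cells of size $\frac12L_*\times\frac12T_*$. Fix two cells, let $X$ be the least excess of a path of the above kind from the first to the second, and let $f$ be the distribution function of $X$. If $\Delta$ is the displacement of one of these paths and $z$ is the centre of the first cell, then $\{X\le h\}\subset E(z,\Delta,h)$ for every $h$. So if one of these paths is marked, then $f(X)<p$, which has probability at most $p$. At most $1600(LT/L_*T_*)^2$ pairs of cells are relevant for paths starting in a translate of $[0,L]\times[0,T]$. By Lemma \ref{animal}, at most $8000\sqrt q\,N$ pieces are marked. Choose $q$ so small that $8000\sqrt q\,\lambda\le\eta/2$, and let $\G$ consist of the unmarked pieces with $h_k\ge-\lambda Y$.
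\end{proof}

With $\eta=\frac12$ the lemma gives, for large $N$,
\begin{equation}\label{negsum}
\textstyle\sum_k(h_k)_-\le CYN.
\end{equation}

\bigskip

We now choose the scales. Let $\gamma_n$ be a geodesic from $0$ to $[(n,0)]$. Almost surely $h(\gamma_n)=o(n)$, and for large $n$ the path $\gamma_n$ has at most $C_1n/C_0$ edges, where $C_1\ge1$. We fix one realization of the weights for which this holds, and for which Lemma \ref{pieces} holds for all rational values of the parameters. This realization serves only to produce numbers and available pairs. All probabilities and norms below refer to the original random weights. However $\gamma_n$ is cut, we have
\begin{equation}\label{totals}
\sum_kx_k=n+O(1),\quad\sum_ky_k=O(1),\quad\sum_kh_k\le o(n),\quad\sum_k|x_k|\le C_1n,
\end{equation}
as $n\to\infty$ with $L$ and $T$ fixed.

Let $V_T(\gamma_n)$ be the maximum of $\sum_t(|y(a_t)-y(a_{t-1})|-T)_+$ over all sequences of vertices $a_0,a_1,\dots$ that occur on $\gamma_n$ in this order. It is non-increasing in $T$ and at most $C_1n$. Let $N_{\rm v}$ be the number of vertical pieces for the parameters $L,T$. Then
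\begin{equation}\label{variation}
(T-T')N_{\rm v}\le V_{T'}(\gamma_n)\quad\text{for }0<T'<T,\qquad V_{2T}(\gamma_n)\le\sum_k|y_k|.
\end{equation}
The first inequality follows by testing with the cut points. The second holds because the height of each vertex differs by less than $T$ from that of the last cut point at or before it.

Let $T_j=2^j$ for $j\ge0$. Along a subsequence of $n$, which we keep from now on, $\vartheta_j=\lim V_{T_j}(\gamma_n)/n$ exists for all $j$. Let $\theta_0$ be the least power of $2$ with $\theta_0\ge C_1$. For $j\ge1$ let $\theta_j$ be the least integer power of $2$ with
\begin{equation*}
\theta_j\ge\max\{\vartheta_j,\,2^{-10}\theta_{j-1}\}.
\end{equation*}
Put $L_j=T_j/\theta_j$ and $J=\{j\ge1:\theta_j>2^{-10}\theta_{j-1}\}$. The sequence $\theta_j$ is non-increasing, and
\begin{equation}\label{scales}
2\le L_{j+1}/L_j\le2^{11},\qquad\vartheta_j\le\theta_j\ \text{ for all }j,\qquad\vartheta_j>\theta_j/2\ \text{ for }j\in J.
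\end{equation}

Let $\Lambda$ be the least power of $2$ with $\Lambda\ge8(C_1+1)$. Let $\kappa\ge48$ and $W\ge8$ be integers, to be fixed in Proposition \ref{horizontal}, and write $\|\cdot\|$ for the norm of $L^\kappa(\P)$. Set
\begin{equation*}
\mathcal N_j(v)=\sup_z\big\|h\big(z,z+v;\Sigma(z,WT_j)\big)_+\big\|
\end{equation*}
and define
\begin{align*}
H_j&=\sup\{\mathcal N_j(d,0):0\le d\le L_j\},\\
\tilde U_j&=\min\{\mathcal N_j(l^+,T_j)+\mathcal N_j(l^-,-T_j):l^\pm\in\Z\cap[0,\Lambda L_j]\}.
\end{align*}
Let $v_j^\pm=(l_j^\pm,\pm T_j)$ attain the minimum. Concatenation gives $\tilde U_{j+1}\le2\tilde U_j$. Let $U_0\ge\max\{1,\tilde U_0\}$ be a large constant, depending only on the law and on $\kappa$, and put $U_j=\max\{\tilde U_j,\sqrt2\,U_{j-1}\}$. Then
\begin{equation}\label{growth}
\sqrt2\,U_j\le U_{j+1}\le2U_j.
\end{equation}

A \emph{step of level $j$} is a move from some $z$ to $z+v$. It is \emph{vertical} if $v=v_j^\pm$, and \emph{horizontal} if $v=(d,0)$ with $0\le d\le L_j$. Its \emph{price} is $h(z,z+v;\Sigma(z,WT_j))_+$, which has norm at most $U_j$ or $H_j$ respectively. The price of a sequence of steps is the sum of their prices.

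The next lemma allows us to reach a random point of a rectangle. Let $A=2\Lambda+2$ and
\begin{align*}
Z_i^-(z)&=\sup\big\{h\big(z-(AL_i,0),\zeta;\Sigma(z,2WT_i)\big)_+:\zeta\in z+Q(L_i,T_i)\big\},\\
Z_i^+(z)&=\sup\big\{h\big(\zeta,z+(AL_i,0);\Sigma(z,2WT_i)\big)_+:\zeta\in z+Q(L_i,T_i)\big\}.
\end{align*}

\begin{lemma}\label{chain}
Let $\Phi\ge1$ and suppose $H_k\le\Phi U_k$ for all $k\le i$. Then $\|Z_i^\pm(z)\|\le C_2\Phi U_i$ for all $z$, where $C_2$ does not depend on $\kappa$, $W$ or $\Phi$.
\end{lemma}
\begin{proof}
Given $\zeta$, let $\zeta_k$ be obtained by rounding both coordinates down to the grid $z+L_k\Z\times T_k\Z$. These grids are nested. Put $\zeta_k^\pm=\zeta_k\pm((\Lambda+1)L_k,0)$. We use the routes
\begin{equation*}
z-(AL_i,0)\to\zeta_i^-\to\dots\to\zeta_0^-\to\zeta,\qquad\zeta\to\zeta_0^+\to\dots\to\zeta_i^+\to z+(AL_i,0).
\end{equation*}
For $k<i$ we have $\zeta_k-\zeta_{k+1}\in[0,L_{k+1}-L_k]\times\{0,T_k\}$. So the leg between $\zeta_k^\pm$ and $\zeta_{k+1}^\pm$ changes $y$ by $0$ or $\pm T_k$, and increases $x$ by an amount between $\Lambda L_k$ and $CL_k$. The same holds with $k=i$ for the two outermost legs. Such a leg consists of at most one vertical step and $C$ horizontal steps of level $k$, so its price has norm at most $C\Phi U_k$.

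The leg is determined by $\zeta_k$, which takes at most $9\cdot2^{12(i-k)}$ values. By Lemma \ref{sums}, \eqref{growth} and $\kappa\ge48$, the largest price at level $k$ has norm at most
\begin{equation*}
C\,2^{(i-k)/4}\,2^{-(i-k)/2}\,\Phi U_i.
\end{equation*}
Between $\zeta$ and $\zeta_0^\pm$ we use straight paths of bounded length. For given $\zeta_0$, the supremum over $\zeta$ of their excess is bounded by a variable of norm at most $U_0$, if $U_0$ is large. So these legs obey the bound for $k=0$. Summing over $k$ proves the claim.
\end{proof}

Our first main estimate says that, in rectangles adapted to the geodesic, horizontal motion is no more expensive than vertical motion.

\begin{proposition}\label{horizontal}
There are $\kappa$, $W$ and $\Phi\ge1$, depending only on the law, such that $H_j\le\Phi U_j$ for all $j\ge0$.
\end{proposition}
\begin{proof}
We choose the parameters in the following order. Take a rational $\eta>0$ with $2^{23}(C_1+3)\eta\le1$, and let $\lambda,q$ be given by Lemma \ref{pieces}. Take integers $s\ge6$ and $r\ge30$ with
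\begin{equation*}
2^{2-s}\lambda\le\eta,\qquad(C_2+2\Lambda)2^{-r/2}\le2^{-10},\qquad(A+2)2^{20-r}\le\tfrac14.
\end{equation*}
Put $p_0=q\,2^{-8-24r-2s}$. Take $\kappa\ge48$ so large that both $M=\lceil40\kappa/p_0\rceil$ and $121\cdot2^{12r+s}$ are at most $2^\kappa$. Finally put $W=2^{s+5}M$. In this proof $K$ denotes constants that depend on the law and on these choices, but not on $\Phi$ or $j$.

Fix $j_0\ge r$, depending only on the law, such that $\min\{L_{j-r},T_{j-r}\}\ge10C_0$ for $j\ge j_0$. For $j<j_0$, straight paths give $H_j\le K$. Let $j\ge j_0$ and assume $H_k\le\Phi U_k$ for $k<j$. We shall show that
\begin{equation}\label{improve}
\mathcal N_j(d,0)\le(K+\Phi/2)U_j\qquad\text{for }L_{j-1}\le d\le L_j.
\end{equation}
For smaller $d$ the induction hypothesis applies directly. So the proposition follows with $\Phi=2K$. Put $i=j-r$ and $S=L_{j-20}$, and note that $(A+2)L_i\le S/4$.

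\medskip
\textbf{Step 1:} Long vertical steps. Suppose $l_i^++l_i^->S/(4W2^r)$. Then we cover the distance $d$ by at most $K$ pairs of steps $v_i^+,v_i^-$, followed by at most $2\Lambda$ horizontal steps of level $i$. The price has norm at most $KU_i+2\Lambda\Phi U_i$, which gives \eqref{improve}. From now on we may therefore assume that
\begin{equation}\label{short}
W2^r\text{ vertical steps of level }i\text{ increase }x\text{ by at most }S/4.
\end{equation}

\medskip
\textbf{Step 2:} Negative excesses. Put $L=\lfloor d-S\rfloor$, $T=T_{j+s}$, $L_*=L_i/4$ and $T_*=T_i/4$. Then $p\ge p_0$ in Lemma \ref{pieces}. We claim that
\begin{equation}\label{Ybound}
Y(L,T)\le(K+2^{18}\Phi)U_j.
\end{equation}
Cover $z+Q(5L,5T)$ by rectangles $z'+Q(L_i,T_i)$ whose centres lie in that set and in $z+L_i\Z\times T_i\Z$. There are at most $2^\kappa$ of them. Put $z^\pm=z\pm(6L_j,0)$. By \eqref{short}, we can go from $z^-$ to $z'-(AL_i,0)$ by at most $W2^r$ vertical steps of level $i$ and $2^{15}$ horizontal steps of level $j-1$. We add $Z_i^-(z')$ and take the maximum over $z'$. By Lemmas \ref{chain} and \ref{sums},
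\begin{equation*}
\Big\|\sup_{\zeta\in z+Q(5L,5T)}h(z^-,\zeta)_+\Big\|\le(K+2^{17}\Phi)U_j,
\end{equation*}
and the same bound holds for $h(\zeta,z^+)$. Every path $\pi$ from $a$ to $b$ satisfies
\begin{equation}\label{sandwich}
-h(\pi)\le h(z^-,a)+h(b,z^+)-h(z^-,z^+).
\end{equation}
Together with \eqref{basic} this proves \eqref{Ybound}.

\medskip
\textbf{Step 3:} A cheap forward piece. Cut $\gamma_n$ with the parameters $L,T$, for large $n$. By \eqref{variation} and \eqref{scales},
\begin{equation*}
N_{\rm v}\le4\theta_jn/T\le2^{2-s}n/L.
\end{equation*}
By \eqref{totals}, we have $N\le(C_1+1)n/L$, and there are at least $n/(3L)$ forward pieces. So at least $n/(4L)$ forward pieces are good. Backward pieces have positive excess. Hence the total excess of the good forward pieces is at most
\begin{equation*}
o(n)+\eta YN+\lambda YN_{\rm v}\le(C_1+3)\eta Yn/L.
\end{equation*}
One of them therefore has excess at most $2^{-21}Y$. By \eqref{Ybound} we obtain a $p_0$-available pair $(\Delta,h)$ with
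\begin{equation*}
\Delta\in[L,L+C_0]\times[-T,T],\qquad h\le(K+\Phi/8)U_j.
\end{equation*}

\medskip
\textbf{Step 4:} Searching for a copy. Fix $z$. For $1\le k\le M$ let $z_k=z+(S/2,8kT)$, and let $E_k$ be a copy of $(\Delta,h)$ at $z_k$. These events are independent. Let $z_k'$ be $z_k+\Delta$ with its height rounded to the nearest element of $y(z)+T_i\Z$. On $E_k$ there is a path of excess at most $h$ from $z_k+Q(L_i,T_i)$ to $z_k'+Q(L_i,T_i)$.

Consider the two legs from $z$ to $z_k-(AL_i,0)$ and from $z_k'+(AL_i,0)$ to $z+(d,0)$. Each increases $x$ by an amount in $[S/4,S]$. By \eqref{short}, each can be made of at most $W2^r$ vertical steps of level $i$ and one horizontal step of level $j-20$. Let $R_k$ be the price of both legs plus $Z_i^-(z_k)+Z_i^+(z_k')$. Since $M\le2^\kappa$,
\begin{equation*}
\|\max_kR_k\|\le KU_i+4\Phi U_{j-20}+4C_2\Phi U_i\le(K+2^{-7}\Phi)U_j.
\end{equation*}

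If no $E_k$ occurs, we use another route. We descend by vertical steps of level $i$ to the height $y(z)-WT_j/4$, make at most $2^{33}$ horizontal steps of level $j-3$, and climb back to $z+(d,0)$. This is possible by \eqref{short}. The vertical steps have total price of norm at most $KU_j$. The horizontal steps depend only on edges below the height $y(z)$, so they are independent of the events $E_k$. Their price, restricted to the event that no $E_k$ occurs, has norm at most
\begin{equation*}
(1-p_0)^{M/\kappa}\,2^{33}\Phi U_j\le e^{-40}\,2^{33}\Phi U_j\le2^{-7}\Phi U_j.
\end{equation*}
All these routes stay in $\Sigma(z,WT_j)$. Adding the bounds, including the one for $h$, gives \eqref{improve}.
\end{proof}

From now on $\kappa$, $W$, $U_0$ and $\Phi$ are fixed, and we absorb them into the constants $C$. Our second main estimate improves on \eqref{growth} at the scales where the geodesic really moves up and down.

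\begin{proposition}\label{vertical}
There are positive integers $r,k_0,i_0$ and $\delta>0$, depending only on the law, such that
\begin{equation*}
U_{i+k_0}\le(1-\delta)\,2^{k_0}U_i\qquad\text{whenever }i\ge i_0\text{ and }i+r+1\in J.
\end{equation*}
\end{proposition}
\begin{proof}
We shall choose a small rational $\eta$, then a large $m=2^r$, then a large integer $M$. The constants $C$ do not depend on these three parameters. Let $i_0$ be such that $\min\{L_i,T_i\}\ge10C_0\theta_0$ for $i\ge i_0$. Put $j=i+r$ and
\begin{equation*}
L=L_j,\quad T=T_j=mT_i,\quad L_*=L_i/4,\quad T_*=T_i/4,\quad\theta=\theta_{j+1}.
\end{equation*}
Then $L\le m^{11}L_i$ and $2^{-10}T\le\theta L\le T$. Let $\lambda,q,p$ be as in Lemma \ref{pieces}, so that $p\ge2^{-8}qm^{-24}$. Lemma \ref{chain} at level $j+3$, together with \eqref{sandwich} and \eqref{basic}, gives
\begin{equation}\label{Ybound2}
Y=Y(L,T)\le CU_j\le CmU_i.
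\end{equation}

\medskip
\textbf{Step 1:} Two lists of pieces. Cut $\gamma_n$ with the parameters $L,T$, for one large $n$. By \eqref{totals}, \eqref{variation} and \eqref{scales}, and since $j+1\in J$,
\begin{equation*}
N\le Cn/L,\qquad\textstyle\sum_k|y_k|\ge\theta n/3.
\end{equation*}
Split the good pieces into $\G^+$, where $y_k>0$, and $\G^-$, where $y_k\le0$. Define
\begin{equation*}
(\xi^\pm,\pm g^\pm,\omega^\pm)=\frac1n\sum_{k\in\G^\pm}(x_k+2AL_i,\ y_k,\ h_k).
\end{equation*}
There are at most $\eta N$ other pieces, each with displacement in $Q(2L,2T)$. For small $\eta$ and large $m$ we therefore obtain from \eqref{totals}, \eqref{negsum} and Lemma \ref{pieces}(i) that
\begin{align*}
&\theta/8\le g^\pm\le C\theta,&&|g^+-g^-|\le C\eta\theta,\\
&|\xi^\pm|\le C_1+1,&&\xi^++\xi^-\ge\tfrac12,\\
&|\omega^\pm|\le CY/L,&&\omega^++\omega^-\le C\eta Y/L.
\end{align*}
Let $b^\pm=(\xi^\pm/g^\pm,\pm1,\omega^\pm/g^\pm)$. The first coordinates of $b^\pm$ lie in $[-\Lambda/\theta,\Lambda/\theta]$. For small $\eta$, the vector $b^++b^-$ has first coordinate at least $c/\theta$, second coordinate $0$, and third coordinate at most $C\eta Y/T$. So there are $t^\pm\in[0,C]$ with
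\begin{equation*}
b^\pm+t^\pm(b^++b^-)=(\Lambda/\theta,\pm1,\bar\omega^\pm),\qquad\bar\omega^++\bar\omega^-\le C\eta U_i/T_i,
\end{equation*}
where we used \eqref{Ybound2}.

Each of these two vectors is a non-negative combination of the vectors $(x_k+2AL_i,y_k,h_k)$, $k\in\G$, with coefficients of sum at most $CN/(n\theta)\le C/T$. By Carath\'eodory's theorem we may assume that at most four coefficients are non-zero. Multiply them by $m^{13}T_i=m^{12}T$ and round them down to integers. For each sign $\sigma\in\{+,-\}$ this gives a list of $B^\sigma\le Cm^{12}$ good pieces, with repetitions.

Rounding changes the total displacement by an element of $Q(16L,8T)$. In particular $B^\sigma\ge m^{12}/3$. For large $m$ we can therefore spread this error evenly over the list. That is, we can assign to each entry $(\Delta,h)$ a vector
\begin{equation}\label{dvec}
d=\Delta+(2AL_i,0)+e,\qquad e\in Q(L_i/4,T_i/4),
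\end{equation}
such that the vectors $d$ in the list sum exactly to $m^{13}T_i(\Lambda/\theta,\sigma1)$. Let $O^\sigma$ be the sum of the excesses $h$ in the list. Since $h\ge-\lambda Y$, rounding increases this sum by at most $4\lambda Y$. Hence
\begin{equation}\label{Osum}
O^++O^-\le C(\eta m^{13}+\lambda m)U_i,\qquad|O^\sigma|\le C\lambda m^{13}U_i.
\end{equation}
The second bound follows from the first and from $O^\sigma\ge-B^\sigma\lambda Y$.

\medskip
\textbf{Step 2:} Inserting one piece. Fix $\sigma$, and write $v=v_i^\sigma$ and $u^\sigma=\mathcal N_i(v)$, so that $u^++u^-\le U_i$. Let $(\Delta,h)$ be an entry of the list, let $d$ be as in \eqref{dvec}, and let $z\in\R^2$. We construct a random variable $R\ge0$ such that, outside an event of probability at most $(1-p)^M$,
\begin{equation}\label{insert}
h\big(z,\ z+16mMv+d;\ \Sigma(z,(16M+4)T)\big)\le h+R,
\end{equation}
and such that
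\begin{equation}\label{meanR}
\E R\le16mM\,u^\sigma+C\sqrt{m\log(1/p)}\;U_i.
\end{equation}

Consider two tracks of $16mM$ steps $v$, the first starting at $z$ and the second at $z+d$. Divide each track into $2M$ groups of $8m$ consecutive steps. Denote the prices of the groups by $\Pi_1',\Pi_1'',\dots,\Pi_M',\Pi_M''$ on the first track and by $\Gamma_1',\Gamma_1'',\dots,\Gamma_M',\Gamma_M''$ on the second. For $1\le k\le M$ put
\begin{equation*}
z_k=z+(16k-8)mv+(AL_i,0),\qquad Z_k=Z_i^-(z_k)+Z_i^+(z_k+\Delta+e),
\end{equation*}
and let $E_k$ be a copy of $(\Delta,h)$ at $z_k$. On $E_k$ we can change from the first track to the second, after $(16k-8)m$ steps, with excess at most $h+Z_k$. Let $I$ be the first $k$ for which $E_k$ occurs, with $I=\infty$ if there is none. Then \eqref{insert} holds on $\{I<\infty\}$ with
\begin{equation*}
R=\sum_{k=1}^M\Big(\Pi_k'\one_{I\ge k}+\Pi_k''\one_{I>k}+Z_k\one_{I=k}+\Gamma_k'\one_{I<k}+\Gamma_k''\one_{I\le k}\Big).
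\end{equation*}

Assume $m\ge2W$. The event $E_k$ depends only on edges in $\Sigma(z_k,3T)$, and the five variables with index $k$ depend only on edges in $\Sigma(z_k,11T)$. Consecutive points $z_k$ differ in height by $16T$. Hence $\P(I=\infty)\le(1-p)^M$, and $\{I\ge k\}$ is independent of $E_k$ and these five variables taken together. This gives
\begin{equation*}
\E[\Pi_k'\one_{I\ge k}+\Gamma_k'\one_{I<k}]\le8mu^\sigma.
\end{equation*}
The event $E_k$ is decreasing, so Harris' inequality and Lemma \ref{chain} give
\begin{equation*}
\E[\Gamma_k''\one_{I\le k}]\le8mu^\sigma\,\P(I\le k),\qquad\E[Z_k\one_{I=k}]\le CU_i\,\P(I=k).
\end{equation*}
For the remaining term we apply Lemma \ref{sums}(ii) to the $8m$ prices in $\Pi_k''$, with residue classes modulo $2W+5$:
\begin{align*}
\E[\Pi_k''\one_{I>k}]&=\P(I>k)\,\E\Pi_k''+\P(I=k)\big(\E\Pi_k''-\E[\Pi_k''\,|\,E_k]\big)\\
&\le8mu^\sigma\,\P(I>k)+C\sqrt{m\log(1/p)}\;U_i\,\P(I=k).
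\end{align*}
Summing over $k$ proves \eqref{meanR}. Note that the error term does not grow with $M$.

\medskip
\textbf{Step 3:} A cheaper move. Let $k_1$ be the least integer with $2^{k_1}\ge100mM\cdot Cm^{12}$, where $Cm^{12}\ge m^{12}$ is the bound for $B^\sigma$. Starting from $z$, apply Step 2 successively to all entries of the list, and then make $2^{k_1}-m^{13}-16mMB^\sigma$ further steps $v_i^\sigma$. The total displacement is
\begin{equation*}
w^\sigma=(2^{k_1}-m^{13})v_i^\sigma+m^{13}T_i(\Lambda/\theta,\sigma1)=2^{k_1}v_i^\sigma+\big(m^{13}(\Lambda T_i/\theta-l_i^\sigma),0\big).
\end{equation*}
Since $\theta\le\theta_i$, we have $l_i^\sigma\le\Lambda T_i/\theta$. Therefore $y(w^\sigma)=\sigma T_{i+k_1}$, and $x(w^\sigma)$ is an integer with
\begin{equation}\label{length}
0\le x(w^\sigma)\le\Lambda T_{i+k_1}/\theta\le\Lambda L_{i+k_1}.
\end{equation}

Let $\mathcal F$ be the event that one of the insertions fails, so that $\P(\mathcal F)\le Cm^{12}(1-p)^M$. On $\mathcal F$ we use the second expression for $w^\sigma$, and reach $z+w^\sigma$ by $2^{k_1}$ vertical and at most $Cm^{23}$ horizontal steps of level $i$. By Proposition \ref{horizontal}, the price $R'$ of this route satisfies $\|R'\|\le Cm^{23}MU_i$.

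Let $X^\sigma(z)$ be the sum of $O^\sigma$, of all the variables $R$, of the prices of the further steps, and of $(|O^\sigma|+R')\one_{\mathcal F}$. It depends only on the edges in $\Sigma(z,2T_{i+k_1})$, and
\begin{equation*}
h\big(z,z+w^\sigma;\Sigma(z,2T_{i+k_1})\big)\le X^\sigma(z),\qquad\|X^\sigma(z)\|\le KU_i,
\end{equation*}
where $K$ depends only on the law and on $\eta,m,M$. Put $e^\sigma=\sup_z\E X^\sigma(z)$. By \eqref{basic}, $e^\sigma\ge0$. By \eqref{Osum}, \eqref{meanR} and the Cauchy--Schwarz inequality,
\begin{align*}
\frac{e^++e^-}{U_i}\le{}&2^{k_1}-m^{13}+C\eta m^{13}+C\lambda m+Cm^{12}\sqrt{m\log(1/p)}\\
&+C\lambda m^{29}M(1-p)^{M/2}.
\end{align*}
First fix $\eta$ with $C\eta\le\frac14$. Since $\log(1/p)\le C\log(m/q)$, we can then fix $m$ so that the next two terms add up to at most $m^{13}/4$. Finally we fix $M$ so that the last term is at most $1$. All three choices depend only on the law, and they give
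\begin{equation}\label{gain}
e^++e^-\le(2^{k_1}-1)U_i.
\end{equation}

\medskip
\textbf{Step 4:} From means to norms. Repeat the move $w^\sigma$ a total of $2^{k_2}$ times, and put $k_0=k_1+k_2$. The variables $X^\sigma(z+tw^\sigma)$ with $t$ in one residue class modulo $5$ are independent. By \eqref{length}, the vectors $2^{k_2}w^\pm$ are admissible in the definition of $\tilde U_{i+k_0}$. Lemma \ref{sums}(i) and \eqref{gain} give
\begin{equation*}
\tilde U_{i+k_0}\le2^{k_2}(2^{k_1}-1)U_i+CK2^{k_2/2}U_i\le(1-2^{-k_1-1})\,2^{k_0}U_i
\end{equation*}
for a fixed large $k_2$. By \eqref{growth} we also have $\sqrt2\,U_{i+k_0-1}\le2^{-1/2}2^{k_0}U_i$. The claim follows with $\delta=2^{-k_1-1}$.
\end{proof}

\section{Regularity of the Surface Energy Density}

So far we have not excluded that $J$ is empty, which can happen for constant weights. The next lemma uses (H2) to show that a path cannot stay cheap in a narrow strip for too long.

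\begin{lemma}\label{fluct}
For every $K\ge1$ there is $K'$, depending only on $K$ and the law, such that for all $w,L\ge1$,
\begin{equation*}
\E h\big(0,(L,0);\Sigma(0,w)\big)\le Kw\quad\Longrightarrow\quad L\le K'w^5.
\end{equation*}
\end{lemma}
\begin{proof}
Let $X=h(0,(L,0);\Sigma(0,w))$. Let $X'$ be its translate by a lattice vector within distance $1$ of $(0,2w+6)$. Then $X$ and $X'$ are independent and have the same law. We can join $0$ and $(L,0)$ to their translates by straight paths. So \eqref{basic} gives
\begin{equation*}
-Cw\le\E\min\{X,X'\}=\E X-\tfrac12\E|X-X'|.
\end{equation*}
Hence $\|X-\E X\|_{L^1}\le CKw$. A straight path also gives $\|X-\E X\|_{L^2}\le CL$.

By (H2) there is $\rho>0$ with $\P(\tau_e\le\tau_*+2\rho)<\frac12$. Call an edge light if $\tau_e\le\tau_*+\rho$ and heavy if $\tau_e>\tau_*+2\rho$. Let $\beta>0$ be the probability that an edge is light. Let $\mathcal E$ be the set of edges in $\Sigma(0,w)\cap\{|x|\le L\}$, and put
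\begin{equation*}
\Xi=\sum_{e\in\mathcal E}\big(\beta-\one_{e\text{ is light}}\big).
\end{equation*}
Since $\#\mathcal E\le CLw$, we have $\|\Xi\|_{L^8}\le C\sqrt{Lw}$.

Let $\pi$ be a self-avoiding optimal path for $X$, which exists by Theorem \ref{known}(ii). If $e$ is not light, replace $\tau_e$ by an independent sample conditioned to be light. This produces the conditional law of the weights given that $e$ is light. It never increases $X$, and it decreases $X$ by at least $\rho$ if $e$ is a heavy edge of $\pi$. Therefore
\begin{equation*}
\E[X\Xi]=\beta\sum_{e\in\mathcal E}\big(\E X-\E[X\,|\,e\text{ is light}]\big)\ge\beta\rho\;\E\,\#\{e\in\pi\cap\mathcal E:e\text{ is heavy}\}.
\end{equation*}
For $L\ge C$, the first $cL$ edges of $\pi$ lie in $\mathcal E$. Theorem \ref{known}(ii), applied to the indicators of the heavy edges, then gives $\E[X\Xi]\ge cL$. By H\"older's inequality,
\begin{equation*}
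cL\le\|X-\E X\|_{L^1}^{3/4}\,\|X-\E X\|_{L^2}^{1/4}\,\|\Xi\|_{L^8}\le CK^{3/4}w^{5/4}L^{3/4}.
\end{equation*}
This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{horizontal} and \eqref{growth}, $H_j\le CT_j$. Lemma \ref{fluct} with $w=WT_j$ gives $L_j\le CT_j^5$, that is,
\begin{equation}\label{thetalow}
\theta_j\ge c\,2^{-4j}.
\end{equation}
The sequence $\theta_j$ is non-increasing and drops by the factor $2^{-10}$ at every $j\notin J$. Hence
\begin{equation*}
\#\big(J\cap[1,n]\big)\ge\tfrac35n-C.
\end{equation*}
So $[0,n]$ contains at least $3n/(5k_0)-C$ non-overlapping intervals $[i,i+k_0]$ to which Proposition \ref{vertical} applies. The ratio $U_j/T_j$ is non-increasing, and it drops by the factor $1-\delta$ across each of these intervals. Thus there is $\alpha\in(0,1]$, depending only on the law, with
\begin{equation}\label{decay}
U_n/T_n\le C\,2^{-4\alpha n}.
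\end{equation}

Let $\theta>0$ be small, and let $n$ be the largest integer with $\Lambda\theta\le c2^{-4n}$, where $c$ is the constant in \eqref{thetalow}. Then $T_n/\theta\ge\Lambda L_n\ge l_n^\pm$. The function $\psi$ is sublinear and vanishes on $\{(x,0):x\ge0\}$. So \eqref{basic} gives
\begin{equation*}
\frac{T_n}\theta\,\psi(1,\pm\theta)=\psi(T_n/\theta,\pm T_n)\le\psi(v_n^\pm)\le U_n.
\end{equation*}
By \eqref{decay}, $\psi(1,\pm\theta)\le C\theta^{1+\alpha}$.

If $|v-u|\le c$, then $c\le x(v)\le C$ and $|y(v)|\le|v-u|$, so \eqref{mainest} follows by homogeneity. For $|v-u|>c$ it follows because $\psi$ is Lipschitz and $\psi(u)=0$. No constant depends on $u$, on $\ell$, or on the realization fixed in Section 4.

Estimate \eqref{mainest} shows that $\mu$ is differentiable at $u$ with derivative $\ell$. Let $\ell'$ be the derivative at $u'\in S^1$, and let $|e|=|u-u'|$. Since $\ell'(u')=\mu(u')\ge\ell(u')$,
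\begin{equation*}
(\ell'-\ell)(e)\le\ell'(u'+e)-\ell(u'+e)\le\mu(u'+e)-\ell(u'+e)\le C|u-u'|^{1+\alpha}.
\end{equation*}
Taking the supremum over $e$ gives $|\nabla\mu(u)-\nabla\mu(u')|\le C|u-u'|^\alpha$.
\end{proof}

\end{document}
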